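\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{\bf Large versus small bids in the AdWords problem:\\ the ratio $1-1/e$ cannot be attained}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the AdWords problem (also known as online budgeted allocation), in which indivisible objects arrive one at a time and must be allocated at once to agents with limited budgets. The optimal competitive ratio is $1-\frac1e$ when bids are vanishingly small relative to budgets. It is also $1-\frac1e$ when bids may be large but each agent uses a single bid value. Whether this ratio can be attained for general bids has remained open. We show that it cannot: no randomised online algorithm has competitive ratio $0.6319$, whereas $1-\frac1e>0.6321$. The result holds against the optimal integral allocation and needs no complexity assumption. It holds even if every budget is $5$, every positive bid is $2$, $3$, $4$ or $5$, and all agents who bid for an object bid the same amount. The proof uses prices, of the same form as those in the primal-dual analysis of random serial dictatorship, to bound the revenue of every online algorithm on a triangle instance. We then insert pairs of objects that are worth more to the optimum than their prices account for.
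\end{abstract}

\noindent{\bf Keywords:} AdWords problem; Online matching; Budget-additive valuations; Randomised algorithms; Primal-dual analysis

\section{Introduction}\label{sec:intro}
We study the problem of allocating a sequence of indivisible objects to agents with budgets. When an object arrives, each agent announces a bid for it, and the object must be allocated irrevocably before the next one is seen. An agent pays the sum of the bids for the objects he receives, or his budget if that is smaller. The aim is to maximise the total payment. This is the \emph{AdWords problem} of Mehta et al.\ \cite{MSVV07}. It is also the problem of online welfare maximisation with budget-additive valuations \cite{LLN06,KPV13}.

The greedy algorithm obtains half of the optimal revenue \cite{LLN06}, and no deterministic algorithm does better in general. Two very different special cases admit the ratio $1-\frac1e$. The first is that of \emph{small bids}, where the largest bid-to-budget ratio tends to zero \cite{KP00,MSVV07,BJN07}. The second is that of \emph{single-valued} agents, each of whom bids either zero or one fixed amount, which may be as large as his budget. Here the ratio is attained by giving the agents random priorities \cite{KVV90,AGKM11}. In both cases $1-\frac1e$ is optimal.

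For general bids much less is known. Huang et al.\ \cite{HZZ20} were the first to beat the greedy algorithm, with a ratio of $0.5016$. On the negative side, the best bound that we know of is the $1-\frac1e$ inherited from the special cases. Finding the best ratio is a long-standing open problem (see, e.g., \cite{Meh13,HTW24,GIU}). The natural candidate for the answer has been $1-\frac1e$, since random priorities remove the need for small bids in the single-valued case. Can they, or any other use of randomness, do the same for general bids? We prove that they cannot.

To see where the difficulty lies, suppose that all budgets are $5$ and that the algorithm has already sold objects of value $4$ to many agents. An object of value $3$ now arrives, and later one of value $2$. Together they fill a budget exactly. An agent who has already spent $4$ can pay only $1$ for either of them. The algorithm could keep the two objects together on an unused agent, but it must place the first without knowing which agents will want the second. This example proves nothing by itself, as the algorithm is allowed to lose a fraction $\frac1e$ of the optimum. The task is to place it in an instance where that allowance has already been used up.

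\paragraph{Contributions of this paper.}
Call an instance \emph{uniform} if each object has a value and every agent bids either that value or zero. We prove the following results.
\begin{enumerate}
\item No randomised online algorithm for the AdWords problem has competitive ratio greater than
\[
1-\frac1e-\frac{11}{17200\,e}\;<\;0.6319 .
\]
This is our main result (Theorem~\ref{thm:main}). It holds for uniform instances with budgets equal to $5$ and values in $\{2,3,4,5\}$, even if the sequence of values is known in advance.
\item On uniform instances, random serial dictatorship has competitive ratio at least $(1-e^{-\lambda})/\lambda$, where $\lambda\ge1$ bounds the factor by which an agent's last object can take him past his budget (Theorem~\ref{thm:rsd}). This is a simple adaptation of known arguments. We include it because its prices have the same form as those used for the main result, and because it shows that $1-\frac1e$ is attainable on uniform instances when no budget can be overshot.
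\end{enumerate}
The first result is numerically close to $1-\frac1e$, and we do not determine the optimal ratio. It does show that general bids are strictly harder than both small bids and single-valued bids.

\paragraph{Discussion of technical contributions.}
Krysta et al.\ \cite{KMRZ19}, building on Devanur et al.\ \cite{DJK13}, analysed random serial dictatorship for the House Allocation problem. Each agent draws a rank $y\in[0,1]$, and the gain from matching him is divided: he keeps the share $e^{y-1}$ and his object receives the share $1-e^{y-1}$. We call the object's share its \emph{price}. A dominance lemma and a monotonicity lemma show that these shares form a feasible dual solution in expectation, whatever order of preference each agent uses. A separate counting argument on the triangle instance shows that the resulting ratio is tight.

We use prices of the same form for the negative result. On a randomly relabelled triangle instance, the revenue that any algorithm earns from an object is at most its price plus the decrease of a certain potential. This recovers the bound $1-\frac1e$. Unlike the counting argument, it also tells us how much an algorithm can gain from extra objects inserted into the instance.

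We apply this to a triangle whose objects have value $4$ at first and value $5$ later. At the point where the value changes, the last unit of a budget has a higher price than the first four. Objects of values $3$ and $2$ inserted at this point can be priced almost entirely at the lower rate, because an agent who has spent $4$ would waste too much of them. The optimum, however, uses one of each to fill all five units. An algorithm may try to imitate this by leaving some agents with an object of value $3$ alone. We make this unprofitable by offering the objects of value $2$ to only a random third of the agents.

\paragraph{Related work.}
The triangle instance and the RANKING algorithm are due to Karp et al.\ \cite{KVV90}. Aggarwal et al.\ \cite{AGKM11} extended RANKING to weighted and single-valued agents. Udwani \cite{Udw23} and Vazirani \cite{Vaz23} studied random priorities for AdWords when the algorithm does not use the budgets. In particular, Udwani obtained the ratio $1-\frac1e$ for small decomposable bids, and Theorem~\ref{thm:rsd} is close to that result.

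The closest negative result is that of Kapralov et al.\ \cite{KPV13}. They showed that no online algorithm for budget-additive valuations is $0.612$-competitive \emph{with respect to the standard linear programming relaxation}. That relaxation can exceed the best allocation by a factor approaching $\frac43$, so their result does not bound the competitive ratio itself. In our instances the relaxation and the best allocation have the same value. Kapralov et al.\ also showed that $\frac12$ is optimal for coverage valuations, for polynomial-time algorithms and assuming $\mathrm{NP}\ne\mathrm{RP}$. Liang et al.\ \cite{LTXZZ23} proved a bound of $0.624$ for one family of budget-oblivious algorithms. Our bound applies to all online algorithms.

Several of our ingredients appear elsewhere. Ma and Simchi-Levi \cite{MS20} use triangle instances with increasing values. Dividing an agent's value into layers with separate prices comes from work on online matching with free disposal \cite{DHKMY16,FHTZ22}. Bounding an online policy by prices and per-agent value functions is a form of Lagrangian relaxation for weakly coupled dynamic programs \cite{AM08}.

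The question of whether randomness can replace a large-capacity assumption has also been studied in neighbouring models. Cheng \cite{Che26} recently answered it positively for reusable resources with a common duration. For edge-weighted matching with free disposal, Farhadi and Hajiaghayi \cite{FH26} have reached the ratio $0.6$.

\paragraph{Organisation of the paper.}
Section~\ref{sec:defs} contains the definitions. In Section~\ref{sec:rsd} we analyse random serial dictatorship with budgets. Section~\ref{sec:cert} shows how prices bound the revenue of an arbitrary algorithm, and Section~\ref{sec:main} proves the main result. Section~\ref{sec:concl} lists some open problems.

\section{Definitions and preliminary observations}\label{sec:defs}
An instance $I$ consists of a set $N$ of \emph{agents} and a sequence $o_1,\dots,o_m$ of \emph{objects}. Agent $i$ has a \emph{budget} $B_i>0$ and a \emph{bid} $b_{it}\ge0$ for each object $o_t$. An \emph{allocation} gives each object to at most one agent. If agent $i$ holds the set $S_i$ of objects, his \emph{load} is
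\[
\ell_i=\min\Big\{B_i,\ \sum_{o_t\in S_i}b_{it}\Big\},
\]
and he is \emph{saturated} if $\ell_i=B_i$. The \emph{revenue} of the allocation is $\sum_{i\in N}\ell_i$. We write $\OPT(I)$ for the maximum revenue of an allocation.

An \emph{online algorithm} knows the agents and their budgets. It learns the bids for $o_t$ when $o_t$ arrives, and must then allocate or discard $o_t$ for good. It may be randomised, and its running time is unrestricted. The instance is fixed independently of its random choices. We write $\ALG(I)$ for its revenue. The algorithm has \emph{competitive ratio} $r$ if there is a constant $a$ such that $\E[\ALG(I)]\ge r\cdot\OPT(I)-a$ for all $I$. Allowing the constant $a$ only strengthens our negative result, and our positive result has $a=0$.

In a \emph{uniform} instance each object $o_t$ has a \emph{value} $z_t>0$, and $b_{it}\in\{0,z_t\}$ for all $i$. Agent $i$ finds $o_t$ \emph{acceptable} if $b_{it}=z_t$. Allocating an object to an agent who finds it unacceptable has the same effect as discarding it. We write $x^+$ for $\max\{x,0\}$.

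We need the easy direction of Yao's principle.

\begin{proposition}[\cite{Yao77}]\label{prop:yao}
Let $I$ be a random instance with finite support, and suppose that $\E_I[\ALG(I)]\le U$ for every deterministic online algorithm. Then every randomised online algorithm has expected revenue at most $U$ on some instance in the support.
\end{proposition}
\begin{proof}
Fixing the random choices of the algorithm makes it deterministic. Hence its revenue, averaged over both $I$ and these choices, is at most $U$. Some instance in the support is no better for the algorithm than this average.
\end{proof}

\section{Random serial dictatorship with budgets}\label{sec:rsd}
\subsection{The algorithm}
All instances in this section are uniform. Each agent $i$ draws a \emph{rank} $Y_i$ independently and uniformly from $[0,1]$. Each arriving object goes to the agent of smallest rank among the unsaturated agents who find it acceptable, and is discarded if there is none. We ignore ties between ranks, which have probability zero.

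The same allocation is produced by a serial dictatorship. The agents take turns in increasing order of rank. In his turn, an agent goes through the remaining acceptable objects in order of arrival, and takes them until he is saturated or none is left. Indeed, under both descriptions $i$ receives $o_t$ if and only if he finds it acceptable, no agent of smaller rank receives it, and his earlier objects do not saturate him.

Let $\lambda\ge1$. An instance has \emph{overshoot at most $\lambda$} if the following holds for every agent $i$: any subsequence of his acceptable objects whose total value is less than $B_i$ without its last object has total value at most $\lambda B_i$ with it. For example, the overshoot is $1$ if $z_1$ divides every budget and each $z_{t+1}$ divides $z_t$.

\subsection{Analysis of the competitive ratio}
We follow the scheme of \cite{DJK13,KMRZ19}. Fix an agent $i$ and the ranks $Y_{-i}$ of all other agents. For each object $o_t$, let the \emph{threshold} $\theta_t$ be the rank of the agent who receives $o_t$ when $i$ is absent, with $\theta_t=1$ if nobody does.

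\begin{lemma}[Dominance]\label{lem:dom}
Either $i$ is saturated at the end, or he receives every acceptable object $o_t$ with $\theta_t>Y_i$.
\end{lemma}
\begin{proof}
The agents before $i$ act as they would in his absence. So every such object remains when his turn comes, and he takes it unless he is saturated first.
\end{proof}

\begin{lemma}[Monotonicity]\label{lem:mon}
For every $Y_i$, if $\theta_t<1$ then $o_t$ is allocated to an agent of rank at most $\theta_t$.
\end{lemma}
\begin{proof}
Let $X'$ and $X$ be the sets of remaining objects with and without $i$. We show that $X'\subseteq X$ throughout, which implies the lemma. This holds initially, and the turn of $i$ only shrinks $X'$. Suppose that in the turn of another agent $j$, an object $o\in X'$ is taken from $X$. Then the objects of $X$ that are acceptable to $j$ and precede $o$ have total value less than $B_j$. The same is true in $X'\subseteq X$, so $j$ also takes $o$ from $X'$.
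\end{proof}

\begin{theorem}\label{thm:rsd}
On uniform instances with overshoot at most $\lambda$, random serial dictatorship has competitive ratio $(1-e^{-\lambda})/\lambda$.
\end{theorem}
\begin{proof}
Let $h(y)=(1-e^{\lambda(y-1)})/\lambda$, which is decreasing with $h(1)=0$. If $o_t$ is allocated to agent $j$, give it the price $\beta_t=z_th(Y_j)$, and otherwise let $\beta_t=0$. Let $\alpha_j$ be the load of $j$ minus the prices of his objects. The revenue is then $\sum_j\alpha_j+\sum_t\beta_t$.

Suppose that an optimal allocation gives agent $i$ the set $S_i$ and the load $\ell^*_i$. Choose $x_t\in[0,1]$ for $o_t\in S_i$ such that $\sum_{o_t\in S_i}x_tz_t=\ell_i^*$, where we may assume that $i$ finds all of $S_i$ acceptable. Fix $Y_{-i}$ and let $Y_i=y$. We claim that
\[
\alpha_i\ \ge\ e^{\lambda(y-1)}\sum_{o_t\in S_i:\ \theta_t>y}x_tz_t .
\]
If $i$ is saturated, his objects have total value at most $\lambda B_i$, so $\alpha_i\ge B_i(1-\lambda h(y))=B_ie^{\lambda(y-1)}$. Otherwise $\alpha_i=\ell_i(1-h(y))\ge\ell_ie^{\lambda(y-1)}$, and Lemma~\ref{lem:dom} applies. This proves the claim. By Lemma~\ref{lem:mon} we also have $\beta_t\ge z_th(\theta_t)$. Hence
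\[
\E_{Y_i}\Big[\alpha_i+\sum_{o_t\in S_i}x_t\beta_t\Big]\ \ge\ \sum_{o_t\in S_i}x_tz_t\Big(\int_0^{\theta_t}e^{\lambda(y-1)}\,dy+h(\theta_t)\Big)\ =\ \frac{1-e^{-\lambda}}{\lambda}\,\ell_i^* .
\]
Take the expectation over $Y_{-i}$ and sum over $i$. The sets $S_i$ are disjoint and the prices are non-negative, so the theorem follows.
\end{proof}

\section{Prices as certificates of impossibility}\label{sec:cert}
We describe a random instance by a fixed finite sequence of \emph{steps} of two kinds. In a \emph{chance step} a random choice is made, whose distribution depends only on the outcomes of earlier chance steps. In an \emph{allocation step} an object arrives, whose bids are determined by the outcomes of earlier chance steps. The instance therefore does not depend on the algorithm.

Fix a deterministic online algorithm. Its allocation after any step is a function of the outcomes so far. A \emph{potential} $\Psi$ assigns to each point between steps a non-negative number that is also a function of the outcomes so far. Its initial value $\Psi_0$ is thus a constant. The \emph{net gain} of a step is the increase in revenue plus the increase in $\Psi$.

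\begin{lemma}\label{lem:cert}
Suppose that there are a potential $\Psi$ and constants $\beta_1,\dots,\beta_m$ such that
\begin{itemize}
\item[(a)] no chance step increases $\Psi$ in expectation, given the earlier outcomes, and
\item[(b)] the net gain of the allocation step for $o_t$ is always at most $\beta_t$.
\end{itemize}
Then $\E[\ALG]\le\Psi_0+\sum_t\beta_t$.
\end{lemma}
\begin{proof}
The net gains of all steps sum to $\ALG+\Psi_{\rm final}-\Psi_0\ge\ALG-\Psi_0$. A chance step does not change the revenue, so by (a) its expected net gain is at most $0$. By (b), the allocation steps contribute at most $\sum_t\beta_t$.
\end{proof}

Our instances maintain a set $A$ of \emph{active} agents. A \emph{round of value $z$} consists of two steps. First, an object of value $z$ arrives that is acceptable to exactly the active agents. Second, an active agent chosen uniformly at random \emph{retires}, that is, he leaves $A$.

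\begin{observation}\label{obs:avg}
Let $R$ be a non-negative function of the load, and let $\Psi=\frac1{|A|}\sum_{i\in A}R(\ell_i)$, with $\Psi=0$ if $A=\emptyset$. Then the retirement in a round does not increase $\Psi$ in expectation.
\end{observation}
\begin{proof}
Let $s=|A|$ before the retirement. If $s=1$ then $\Psi$ becomes $0$. Otherwise each active agent stays with probability $\frac{s-1}{s}$ and then has coefficient $\frac1{s-1}$, so his expected coefficient is $\frac1s$.
\end{proof}

The next lemma will be used to add up the prices of consecutive rounds.

\begin{lemma}\label{lem:sum}
Let $a<b$ be positive integers and let $c>0$.
\begin{itemize}
\item[(i)] If $c\le a$, then $\sum_{s=a+1}^{b}(1-c/s)\le b-a-c\ln(b/a)+1$.
\item[(ii)] If $c\le b$, then $\sum_{s=1}^{b}(1-c/s)^+\le b-c-c\ln(b/c)+1$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $f(s)=(1-c/s)^+$ is non-decreasing and takes values in $[0,1]$. Bound $f(b)$ by $1$, and every other term $f(s)$ by $\int_s^{s+1}f$. The two sums are then at most $1+\int_a^bf$ and $1+\int_c^bf$ respectively.
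\end{proof}

\begin{example}\label{ex:triangle}
The \emph{triangle instance} has $n$ agents with budget $1$, all active initially, and $n$ rounds of value $1$. Its optimum is $n$. Use the potential of Observation~\ref{obs:avg} with $R(0)=n/e$ and $R(1)=0$. A round with $s$ active agents has net gain at most $(1-\frac{n}{es})^+$. Writing $y=\ln(n/s)$, this is $(1-e^{y-1})^+$, the price used in Theorem~\ref{thm:rsd} for $\lambda=1$. Lemmas~\ref{lem:cert} and~\ref{lem:sum} give the familiar bound $\E[\ALG]\le(1-\frac1e)n+1$.
\end{example}

\section{The impossibility result for general bids}\label{sec:main}
\subsection{The instance}
Let $k$ be a positive integer. The random instance $I_k$ has $114k$ agents, each with budget $5$, and all of them are active initially. There are four phases.
\begin{description}
\item[Phase 1.] There are $54k$ rounds of value $4$. This leaves $60k$ active agents.
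\item[Phase 2.] There arrive $k$ objects of value $3$, each acceptable to exactly the active agents. Nobody retires.
\item[Phase 3.] A set $T$ of $20k$ active agents is chosen uniformly at random. There arrive $k$ objects of value $2$, each acceptable to exactly the agents in $T$. Then a set $D\subseteq T$ of $k$ agents is chosen uniformly at random, and these agents retire. This leaves $59k$ active agents.
\item[Phase 4.] There are $59k$ rounds of value $5$.
\end{description}

\begin{lemma}\label{lem:opt}
Every realisation of $I_k$ has $\OPT=516k$.
\end{lemma}
\begin{proof}
Give the object of each round to the agent who retires in that round. Give each agent in $D$ one object of value $3$ and one of value $2$. No budget is exceeded, and every object goes to an agent who finds it acceptable. The revenue therefore equals the total value of all objects, which is $4\cdot54k+3k+2k+5\cdot59k=516k$.
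\end{proof}

Fix a deterministic online algorithm for the rest of this section. The following is immediate from the values of the objects.

\begin{observation}\label{obs:loads}
Every load lies in $\{0,4,5\}$ during Phase 1, in $\{0,3,4,5\}$ during Phase 2, and in $\{0,2,3,4,5\}$ afterwards.
\end{observation}

\subsection{The potential and the prices}
We treat the first four units of a budget and the last unit as two separate layers, with constants $c_1$ and $c_2$ playing the role of $n/e$ in Example~\ref{ex:triangle}. A third constant $\delta$ accounts for the advantage of having load exactly $3$ when the objects of value $2$ arrive. All decimal numbers in the following definitions are exact. Let
\[
c_1=\frac{112.1\,k}{e},\qquad c_2=\frac{59\,k}{e},\qquad \delta=\frac{0.855}{e},
\]
and note that $112.1=1.9\cdot59$ and $1.9=114/60$. Define
\[
R(\ell)=(4-\ell)c_1+c_2\quad\text{for }0\le\ell\le4,\qquad R(5)=0 .
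\]
Let $\chi(\ell)=1$ if $\ell=3$, and $\chi(\ell)=0$ otherwise. The potential is given by
\begin{align}
\Psi&=\frac1{|A|}\sum_{i\in A}R(\ell_i) &&\text{in Phases 1 and 4,}\label{eq:p14}\\
\Psi&=\sum_{i\in A}\Big(\frac{R(\ell_i)}{60k}+\frac\delta3\,\chi(\ell_i)\Big) &&\text{in Phase 2,}\label{eq:p2}\\
\Psi&=\sum_{i\in A\setminus T}\frac{R(\ell_i)}{59k}+\sum_{i\in T}\Big(\frac{19}{20}\cdot\frac{R(\ell_i)}{59k}+\delta\,\chi(\ell_i)\Big) &&\text{in Phase 3.}\label{eq:p3}
\end{align}
Formula \eqref{eq:p3} applies from just after the choice of $T$ until just before the choice of $D$. As before, $\Psi=0$ when $A=\emptyset$. At the end of Phase 1 we have $|A|=60k$ and no load equals $3$, so \eqref{eq:p14} and \eqref{eq:p2} agree there. The potential is non-negative, and $\Psi_0=4c_1+c_2$.

The prices are as follows, where $s$ is the number of active agents when the object arrives. This number is the same in every realisation, so the prices are constants.
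\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cccl}
\hline
Phase & Value & Range of $s$ & Price\\ \hline
1 & 4 & $60k<s\le114k$ & $4(1-c_1/s)$\\
2 & 3 & $s=60k$ & $3-5.32/e$\\
3 & 2 & $s=60k$ & $2-3.61/e$\\
4 & 5 & $1\le s\le59k$ & $4(1-c_1/s)^++(1-c_2/s)^+$\\ \hline
\end{tabular}
\end{center}

\subsection{Analysis of the steps}
We now verify the two hypotheses of Lemma~\ref{lem:cert}. The only numerical fact needed is $2.66<e<3$.

\begin{lemma}\label{lem:chance}
No chance step of $I_k$ increases $\Psi$ in expectation.
\end{lemma}
\begin{proof}
The retirements in Phases 1 and 4 are covered by Observation~\ref{obs:avg}. Two chance steps remain.

\smallskip\noindent{\bf The choice of $T$.} Each active agent belongs to $T$ with probability $\frac13$. The expected coefficient of $R(\ell_i)$ in \eqref{eq:p3} is therefore
\[
\Big(\frac23+\frac13\cdot\frac{19}{20}\Big)\frac1{59k}=\frac1{60k},
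\]
and that of $\chi(\ell_i)$ is $\delta/3$. So the expectation of \eqref{eq:p3} equals \eqref{eq:p2}.

\smallskip\noindent{\bf The choice of $D$.} Each agent in $T$ stays active with probability $\frac{19}{20}$, and each agent in $A\setminus T$ stays active with certainty. Exactly $59k$ agents stay. The expectation of \eqref{eq:p14} after the step thus equals \eqref{eq:p3} with the non-negative terms $\delta\chi(\ell_i)$ removed.
\end{proof}

\begin{lemma}\label{lem:alloc}
The net gain of every allocation step of $I_k$ is at most the price of its object.
\end{lemma}
\begin{proof}
If no load changes then the net gain is $0$. This suffices, since all prices are non-negative, as the cases below confirm. Otherwise the object goes to an unsaturated agent who finds it acceptable, and only his term in $\Psi$ changes. We write $\ell\to\ell'$ for the change in his load. Observation~\ref{obs:loads} lists the possible values of $\ell$.

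\smallskip\noindent{\bf Phase 1.} We have $c_1/s<1.9/e<\frac34$, so the price $4(1-c_1/s)$ exceeds $1$.
\begin{itemize}
\item $0\to4$: the net gain is $4-4c_1/s$, which equals the price.
\item $4\to5$: the net gain is $1-c_2/s<1$.
\end{itemize}

\noindent{\bf Phase 2.} Since $e>2.66$, the price $3-5.32/e$ exceeds $1$.
\begin{itemize}
\item $0\to3$: the net gain is
\[
3-\frac{3c_1}{60k}+\frac\delta3=3-\frac{5.605}{e}+\frac{0.285}{e}=3-\frac{5.32}{e},
\]
which equals the price.
\item $3\to5$: the net gain is
\[
2-\frac{c_1+c_2}{60k}-\frac\delta3=2-\frac1e\Big(\frac{171.1}{60}+0.285\Big)<2-\frac3e<1 .
\]
\item $4\to5$: the net gain is $1-c_2/(60k)<1$.
\end{itemize}

\noindent{\bf Phase 3.} The price $2-3.61/e$ is positive. The agent belongs to $T$, so his term $R(\ell_i)$ has coefficient $w=\frac{19}{20}\cdot\frac1{59k}$. We have $wc_1=1.805/e$ and $wc_2=0.95/e$.
\begin{itemize}
\item $0\to2$ or $2\to4$: the net gain is $2-2wc_1=2-3.61/e$, which equals the price.
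\item $3\to5$: the net gain is
\[
2-wc_1-wc_2-\delta=2-\frac{1.805+0.95+0.855}{e}=2-\frac{3.61}{e},
\]
which equals the price.
\item $4\to5$: the net gain is $1-wc_2=1-0.95/e$. The price exceeds this by $1-2.66/e>0$.
\end{itemize}

\noindent{\bf Phase 4.} The price is non-negative by definition. For $\ell\to5$ with $0\le\ell\le4$, the net gain is
\[
5-\ell-\frac{R(\ell)}{s}=(4-\ell)\Big(1-\frac{c_1}{s}\Big)+\Big(1-\frac{c_2}{s}\Big)\le4\Big(1-\frac{c_1}s\Big)^++\Big(1-\frac{c_2}s\Big)^+.\qedhere
\]
\end{proof}

\subsection{The bound on the competitive ratio}
\begin{lemma}\label{lem:total}
Every deterministic online algorithm satisfies
\[
\E[\ALG(I_k)]\le\Big(516-\frac{516.33}{e}\Big)k+9 .
\]
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:cert}, \ref{lem:chance} and~\ref{lem:alloc}, it is enough to bound $\Psi_0$ plus the sum of the prices. Since $c_2<c_1<59k$, Lemma~\ref{lem:sum} applies. The prices in Phase 1 sum to at most
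\[
4\big(54k-c_1\ln1.9+1\big),
\]
and the prices in Phase 4 sum to at most
\[
4\Big(59k-c_1-c_1\ln\frac{59k}{c_1}+1\Big)+\Big(59k-c_2-c_2\ln\frac{59k}{c_2}+1\Big).
\]
By the choice of $c_1$ and $c_2$ we have $\ln1.9+\ln(59k/c_1)=1$ and $\ln(59k/c_2)=1$. Adding $\Psi_0=4c_1+c_2$ to the two sums therefore gives at most
\[
511k-4c_1-c_2+9=\Big(511-\frac{507.4}{e}\Big)k+9 .
\]
The prices in Phases 2 and 3 sum to $(5-8.93/e)k$. Adding this completes the proof.
\end{proof}

The gain comes entirely from Phases 2 and 3. Had the $k$ pairs been priced at $5-8.6/e$ each, the total would have been $516k(1-\frac1e)+9$. Their actual price is $5-8.93/e$.

\begin{theorem}\label{thm:main}
No randomised online algorithm for the AdWords problem has competitive ratio greater than
\[
1-\frac1e-\frac{11}{17200\,e}=0.63188\ldots
\]
The result holds even for uniform instances in which all budgets equal $5$, all values lie in $\{2,3,4,5\}$, and the sequence of values is known in advance.
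\end{theorem}
\begin{proof}
By Proposition~\ref{prop:yao} and Lemma~\ref{lem:total}, for every randomised algorithm and every $k$ there is a realisation of $I_k$ on which the expected revenue is at most $(516-516.33/e)k+9$. Its optimum is $516k$ by Lemma~\ref{lem:opt}. Letting $k$ tend to infinity, the competitive ratio is at most
\[
1-\frac{516.33}{516\,e}=1-\frac1e-\frac{11}{17200\,e}.
\]
The sequence of values is the same in all realisations of $I_k$, so revealing it does not affect the argument.
\end{proof}

\begin{corollary}
The bound of Theorem~\ref{thm:main} also holds if an object may be allocated only to an agent whose remaining budget covers his whole bid.
\end{corollary}
\begin{proof}
An algorithm for this variant is also an algorithm in our model, with the same revenue. The optimal allocation of Lemma~\ref{lem:opt} exceeds no budget, so it remains feasible.
\end{proof}

\section{Conclusion}\label{sec:concl}
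We have shown that the ratio $1-\frac1e$, which is optimal for small bids and for single-valued agents, cannot be attained in the AdWords problem with general bids. The optimal ratio is at least $0.5016$ \cite{HZZ20} and less than $0.6319$, and its exact value remains open. We chose our parameters so that the proof can be checked by hand. Lemma~\ref{lem:cert} applies equally to instances with more values and more phases, and a systematic search among these may lower the bound.

Our instances contain objects whose value equals a whole budget. It would be interesting to know whether $1-\frac1e$ becomes attainable once every bid is at most some fixed fraction of the budget, for example one half. Our argument also depends on an agent adding up two different bids. It therefore leaves open whether $1-\frac1e$ can be attained in edge-weighted matching with free disposal, where only an agent's best object counts.

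\end{document}
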